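\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\title{Link cobordisms and triply graded homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\kk{\Bbbk}
\def\lra{\longrightarrow}
\def\Hom{\mathrm{Hom}}
\def\HH{\mathrm{HH}}
\def\Cob{\mathbf{Cob}^+}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\bH{\mathbf H}
\def\gl{\mathfrak{gl}}
\newcommand{\step}[1]{\bigskip\noindent{\bf #1}\nopagebreak\medskip\nopagebreak}

\begin{document}
\maketitle

\begin{abstract}
We prove that the triply graded link homology of Khovanov and Rozansky is functorial. An oriented cobordism in $\R^3\times[0,1]$, each component of which reaches the outgoing end, induces a homomorphism that depends only on its isotopy class. The result holds over $\Z$ with no sign ambiguity, and the condition on components cannot be dropped. Ribbon concordances induce split injections.
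\end{abstract}

\section{Triply graded homology as a limit}

Khovanov and Rozansky [KR2] attached triply graded groups to a braid and proved that, up to isomorphism and an overall shift, they depend only on the closure of the braid. That theorem singles out no isomorphism and assigns nothing to a surface between two links. Its authors also observed that some surfaces cannot be given maps. We show that the theory is nevertheless a functor, as long as every component of the surface reaches the outgoing end. We use the language of Soergel bimodules and $\gl(N)$ foams; the results we need about them are listed in Section~\ref{sec-proofs}.

We begin with the groups, in the bimodule form of [K1] and with Rasmussen's differentials [Ra] built in. Three gradings are recorded by variables $q,a,t$, and $t$ is homological. Let $R=\Z[x_1,\dots,x_n]$, with $x_i$ of degree $q^2$, and let $B_i=q^{-1}R\otimes_{R^{s_i}}R$. To a positive and a negative crossing of strands $i$ and $i+1$ assign
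\begin{equation}\label{crossings}
a^{-1}\big(qR\lra B_i\big),\qquad a\big(B_i\lra q^{-1}R\big).
\end{equation}
Here $R$ sits in degree $t^0$, and the differential $\partial$ is the usual unit or counit. The tensor product over the crossings of a braid word $\beta$ is the Rouquier complex $T_\beta$.

Let $B$ be a tensor product of $B_i$'s, and write $x_i$, $y_i$ for the left and right actions on it. Its Hochschild cohomology $\HH^*(B)$ is the cohomology of
$$B\otimes\textstyle\bigwedge[\theta_1,\dots,\theta_n]\quad\text{with differential}\quad\sum_i(x_i-y_i)\theta_i,\qquad \deg\theta_i=a^2t^{-1}.$$
Let $\sigma_k$ and $h_k$ be the elementary and complete symmetric polynomials in $n$ variables. Choose homogeneous $\gamma_{ki}$ with $\sigma_k(x)-\sigma_k(y)=\sum_i\gamma_{ki}(x,y)(x_i-y_i)$. Since this expression vanishes on $B$, the contractions $D_k=\sum_i\gamma_{ki}\,\partial/\partial\theta_i$ act on $\HH^*(B)$. They square to zero, anticommute, and are natural in $B$. For a polynomial $P=\sum_m b_mx^m$ put
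$$d_P=\sum_{m,k}(-1)^{k-1}b_m\,h_{m+1-k}\,D_k .$$
On $\HH^*(B)$ we have $x_i=y_i$, so $D_k\theta_i+\theta_iD_k=\partial\sigma_k/\partial x_i$. The identity $\sum_k(-1)^{k-1}h_{m+1-k}\,\partial\sigma_k/\partial x_i=x_i^m$ then gives
\begin{equation}\label{clifford}
d_P\theta_i+\theta_id_P=P(x_i).
\end{equation}

Fix a commutative noetherian ring $\kk$ and a finite set $X$ of nonnegative integers. Let
$$S=\Z[c_i:i\in X],\qquad \deg c_i=q^{-2i}a^2,\qquad p=\sum_{i\in X}c_ix^i.$$
Define $H_p(\beta)$ as the homology of the total complex
$$C_p(\beta)=\big((qa^{-1})^n\,\HH^*(T_\beta)\otimes S\otimes\kk,\ \partial+d_p\big).$$
Two cases matter most.

When $X$ is empty, $H_0(\beta)$ is the unreduced HOMFLYPT homology. Its value on the unknot is $qa^{-1}\kk[x]\otimes\bigwedge[\theta]$.

When $X=\{0\}$ we have $d_p=c_0D_1$ and $D_1\theta_1+\theta_1D_1=1$. For $n\geq1$ the complex is therefore quasi-isomorphic to $(\ker D_1,\partial)$. The kernel of $D_1$ on $\HH^*(B)$ is the Koszul homology of $B$ for the elements $x_i-y_i$ with $i\geq2$. This is the group that [KR2, Section 2.1] assigns to a resolved diagram. So for $\kk=\Q$, and after regrading, $H_{c_0}$ is the original theory of [KR2], and $c_0$ plays the role of the parameter in its potential.

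\medskip

Let $\Cob$ be the following category. Its objects are oriented links in $\R^3$. Its morphisms are isotopy classes, relative to the boundary, of smooth compact oriented cobordisms $\Sigma\subset\R^3\times[0,1]$ such that \emph{every component of $\Sigma$ meets $\R^3\times\{1\}$}. It contains all isotopies, concordances, births and saddles, and all connected cobordisms ending on a nonempty link. The surfaces may have local maxima.

We obtain maps for these surfaces from $\gl(N)$ homology by letting $N$ grow. For a sequence of abelian groups write $\prod'V_\nu=\prod V_\nu/\bigoplus V_\nu$, and write $V^\infty$ when all $V_\nu$ equal $V$. For large integers $\nu$ set
$$N_\nu=2^{2^\nu},\qquad S_\nu=S/(c_i:i\in X)^\nu,\qquad Q_\nu=x^{N_\nu}+p\in S_\nu[x],$$
and grade $S_\nu$ by putting $a=q^{N_\nu}$. Any link diagram $D$, braided or not, has a $\gl(N_\nu)$ foam complex $C_{Q_\nu}(D)$, in which a circle is assigned $S_\nu[x]/Q_\nu$. Define a complex $M(D)$ by declaring its part of degree $q^ia^j$ to be
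\begin{equation}\label{defM}
M(D)_{i,j}={\prod_\nu}'\ \big(C_{Q_\nu}(D)\otimes\kk\big)_{i+jN_\nu},
\end{equation}
where the subscript on the right is the $q$-degree.

Let $E$ be the set of edges of $D$. Dots make $M(D)$ a complex of modules over $\Z[E]=\Z[x_e:e\in E]$. Let $\Lambda M(D)$ be its graded derived completion at the ideal $(x_e:e\in E)$, and let $\bH(D)$ be the homology of $\Lambda M(D)$.

For example, take $p=0$ and let $D$ be a circle. The powers $x^s$, $x^{N_\nu/2+s}$ and $x^{N_\nu-1-s}$, with $s$ independent of $\nu$, fill the $a$-degrees $-1$, $0$ and $1$ of $M(D)$. Completion keeps the first part, kills the second, and turns the third into $\theta\,\kk^\infty[x]$.

\begin{prop}\label{p-functor}
A movie $m$ from $D$ to $D'$ that represents a morphism of $\Cob$ induces a map $\bH(m):\bH(D)\to\bH(D')$. These maps respect composition and depend only on the isotopy class of the surface.
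\end{prop}

\begin{prop}\label{p-braid}
For the closure $\hat\beta$ of a braid there is a preferred isomorphism $\bH(\hat\beta)\cong H_p(\beta)^\infty$ in each tridegree.
\end{prop}

For a movie between closed braids, $\bH(m)$ is thus given in each tridegree by a sequence of homomorphisms $f_\nu:H_p(\beta)\to H_p(\beta')$. This sequence stabilizes up to sign.

\begin{prop}\label{p-stable}
For each $\nu$ one can attach a sign to each of the finitely many types of Reidemeister and Morse moves so that the following holds. Let $m$ be a movie between closed braids that represents a morphism of $\Cob$, and let $\varepsilon_\nu(m)$ be the product of the signs of its moves. Then in each tridegree $f_{\nu+1}=\varepsilon_\nu(m)f_\nu$ for all large $\nu$.
\end{prop}

From these propositions we deduce the main result.

\begin{theorem}\label{t-main}
For every $\kk$ and $X$ there is a functor $H_p$ from $\Cob$ to triply graded $S\otimes\kk$-modules that takes $\hat\beta$ to $H_p(\beta)$ and has the following properties.
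\begin{itemize}
\item[(a)] $H_p(\Sigma)$ is homogeneous of degree $(qa^{-1})^{\chi(\Sigma)}$.
\item[(b)] If $\Sigma$ goes from $\hat\beta$ to $\hat\beta'$, and strand $i$ of $\beta$ and strand $j$ of $\beta'$ lie on the same component of $\Sigma$, then $H_p(\Sigma)x_i=x_jH_p(\Sigma)$.
\item[(c)] A Reidemeister II or III move inside a braid induces, up to sign, the map given by the usual homotopy equivalence of Rouquier complexes.
\end{itemize}
\end{theorem}

Applied to isotopies, with $\kk=\Q$ and $p=c_0$, the theorem recovers the invariance theorem of [KR2]. It also supplies a definite isomorphism for each isotopy class of isotopies. For a knot $K$ the reduced homology of [KR2] is $H_{c_0}(K)/xH_{c_0}(K)$. By (b), this finite-dimensional theory is a functor on connected cobordisms between knots.

A concordance is \emph{ribbon} if it has no local maxima.

\begin{theorem}\label{t-ribbon}
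If $\Sigma$ is a ribbon concordance from a link $L$ to a link $L'$, then $H_p(\Sigma)$ embeds $H_p(L)$ as a direct summand of $H_p(L')$, preserving all three gradings.
\end{theorem}

The condition on components cannot be removed. Let $U$ be the unknot.

\begin{prop}\label{p-sharp}
Let $p=0$ or $p=c_0$, and let $\kk\neq0$. No functor with these groups and with property (a) can be defined on a category that contains $\Cob$ and the cobordism $U\sqcup U\to U$ made of a cylinder and a disc.
\end{prop}

Several improvements of [KR2] precede ours. Wu [W] fixed the overall shift, and Krasner [Kr] treated integer coefficients. Elias and Krasner [EKr] proved functoriality for braid cobordisms. The original complex fails to be invariant under the antiparallel Reidemeister II move [A], [BM]. Ballinger and Conners [BC] recently extended the theory to all oriented tangles; they record that functoriality under general link cobordisms was not known. Khovanov [K2, Section 5] had conjectured that a finite-dimensional variant of the theory is a projective functor on connected cobordisms.

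Our argument rests on the functoriality of $\gl(N)$ homology, proved projectively in [KR1] and strictly by Ehrig, Tubbenhauer and Wedrich [ETW]. That reduced HOMFLYPT homology of a knot is the large $N$ limit of $\gl(N)$ homology was predicted in [DGR] and proved in [Ra]. Higgins [H] uses such a limit for rational tangles. Taking a product over growing ranks follows an idea from Deligne's work on interpolation categories [D]. Lemma~\ref{l-resolve} below is an integral foam version of results of [Ra], and Lemma~\ref{l-compare} is a form of the decomposition theorem of Rose and Wedrich [RoW]. Theorem~\ref{t-ribbon} uses Zemke's argument [Z], which was adapted to Khovanov and $\gl(N)$ homology in [LZ], [Ka] and [CGL+].

The new work lies in two places. First, a homotopy class of chain maps does not determine a map of completions, and a movie may contain deaths, which do not act on completions at all. We handle this by recording a support condition with each map. Second, we must compare cobordism maps for different $N$, in order to descend from $\kk^\infty$ to $\kk$.

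We end the section with some comments on the scope of the result.

\begin{itemize}
\item The construction involves one choice, of an infinite set of indices $\nu$. Another choice changes the functor only by a sign for each type of elementary move.
\item We work in $\R^3$, as do [KR2], [K2] and [ETW]. For $S^3$ one would need the sweep-around property of [MWW] with supports, which we do not prove.
\item We obtain Khovanov's conjectured functoriality for knots, and for all links with the original infinite-dimensional groups. We do not construct the finite-dimensional variant for links with several components that he proposed.
\end{itemize}

\section{Proofs}\label{sec-proofs}

\step{1. Facts about foams.}

Let $A$ be a commutative ring and $P\in A[x]$ a monic polynomial of degree $N\geq2$. Equivariant $\gl(N)$ foams are defined over the symmetric polynomials in $X_1,\dots,X_N$ with integer coefficients. We specialize them by $\prod(x-X_i)\mapsto P$. Write $\langle F\rangle_P$ for the evaluation of a closed foam and $\cF_P(\Gamma)$ for the state space of a closed web. Morphism spaces between webs with boundary are state spaces of closed webs. We use the following known results.

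\medskip\noindent
(F1) [RW] The evaluation is a sum over colorings $c$ of the facets by sets of pigments:
$$\langle F\rangle=\sum_c\langle F,c\rangle,\qquad
\langle F,c\rangle=\pm\frac{\text{product of the decorations, evaluated at }c}{\prod_{i<j}(X_i-X_j)^{\chi(F_{ij})/2}}.$$
Here $F_i$ is the closed surface carrying pigment $i$, and $F_{ij}$ is the symmetric difference of $F_i$ and $F_j$. The sign is unaffected if we append pigments that $c$ does not use. The degree of a foam is an affine function of $N$ with integer coefficients.

\medskip\noindent
(F2) [RW] The functor $\cF_P$ is monoidal, and $\cF_P(\Gamma)$ is free with graded rank the MOY evaluation of $\Gamma$. In particular, the gluing pairing is perfect, and the trace of a foam is the evaluation of its closure. Symmetric polynomials migrate across seams.

A thin circle has state space $A[x]/P$. Up to sign, a cap extracts the coefficient of $x^{N-1}$, and a tube joining two thin sheets equals the divided difference $P[x,x']=(P(x)-P(x'))/(x-x')$. A wide edge with one side closed up is a sum of $N-1$ arcs. The inclusions are a cup with $j$ dots, $0\leq j\leq N-2$, followed by a zip.

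\medskip\noindent
(F3) [EKh], [MV], [QR] For a word $\mathbf i$ let $B_{\mathbf i}$ be the product of the $B_i$, and let $W_{\mathbf i}$ be the corresponding web of wide edges. The Elias--Khovanov diagrams give bimodule maps defined over $\Z$, and they span all maps between the $B_{\mathbf i}$ over $\Q$. Over $\Q$ there is a monoidal functor taking $B_{\mathbf i}$ to $W_{\mathbf i}$, the $x_i$ to dots, and units and counits to zips and unzips, up to sign. Each generator goes, up to sign, to a foam whose horizontal sections are upward webs.

\medskip\noindent
(F4) [ETW] A tangle diagram $T$ in a disc has a complex of webs $C_P(T)$, built from (\ref{crossings}) with $a=q^N$. Reidemeister moves give homotopy equivalences of degree zero, and Morse moves give cups, caps and saddles, up to sign. These maps commute with planar gluing and with base change. A movie of a surface $\Sigma$ between links has $q$-degree $(1-N)\chi(\Sigma)$. The two sides of each Carter--Saito movie move give homotopic maps of complexes of webs in the disc. As explained in [ETW], all of this holds over $\Z$.

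\medskip

We also need two standard consequences of the definitions. Suppose that $e$ and $e'$ are the two edges of one strand at a crossing. Then $x_e-x_{e'}$ is null-homotopic, by the reversed zip or unzip. \emph{This homotopy commutes with all edge variables.}

Next, let $T$ be one side of a Reidemeister move, with $l\leq3$ strands. Its crossings can be removed by gluing crossings to its boundary, and these gluings are invertible functors. Hence the homotopy classes of endomorphisms of $C_P(T)$ of homological degree zero form the ring
\begin{equation}\label{rigid}
(A[x]/P)^{\otimes l}.
\end{equation}
This is Bar-Natan's argument [BN]; see also [ETW].

\step{2. A resolution of the state spaces.}

Let $B=B_{\mathbf i}$, let $W=W_{\mathbf i}$, and let $\widehat W$ be the closure of $W$.

\begin{lemma}\label{l-resolve}
Each $\HH^k(B)$ is a finitely generated free module over $R^{S_n}=\Z[\sigma_1,\dots,\sigma_n]$. There is an exact sequence of $R\otimes A$-modules, natural in $B$,
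$$0\lra\HH^n(B)\otimes A\xrightarrow{d_P}\cdots\xrightarrow{d_P}\HH^0(B)\otimes A\lra\cF_P(\widehat W)\lra0 .$$
Its last map is given by (F3). It is homogeneous when $P$ is, if $\HH^*(B)$ is shifted by $(qa^{-1})^n$ and $a=q^N$.
\end{lemma}

\emph{Proof:} It suffices to treat the universal monic $P$. All terms will be free over $A$, so exactness survives base change. We first prove four statements.
\begin{itemize}
\item[(i)] $\HH^k(B)$ is finitely generated and free over $R^{S_n}$.
\item[(ii)] $\HH^0(B)=\Hom(R,B)$ is spanned over $\Z$ by Elias--Khovanov diagrams. Hence (F3) defines a map to $\cF_P(\widehat W)$ over $\Z$.
\item[(iii)] The map $\HH^0(B)\otimes A\to\cF_P(\widehat W)$ is onto.
\item[(iv)] The graded Euler characteristic of $(qa^{-1})^n\HH^*(B)$ at $a=q^N$ is the MOY evaluation of $\widehat W$.
\end{itemize}
Integral diagrams give the isomorphisms
$$B_iB_i\cong qB_i\oplus q^{-1}B_i,\qquad B_iB_{i+1}B_i\oplus B_{i+1}\cong B_{i+1}B_iB_{i+1}\oplus B_i,$$
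and $B_iB_j\cong B_jB_i$ for $|i-j|>1$. They also make $B_i$ biadjoint to itself. The adjunctions give $R^{S_n}$-linear isomorphisms $\HH^*(B_iB)\cong\HH^*(BB_i)$, and on $\HH^0$ these are compatible with (F3).

Braid moves and cyclic permutations turn any word into one that either has two equal adjacent letters or is strictly increasing [GP, Theorem 3.2.9]. By induction on length it is enough to prove (i)--(iv) for increasing words. These split into blocks, so we may take $\mathbf i=(1,2,\dots,n-1)$.

In this case $B$ is the quotient of the polynomial ring on the thin edges by a regular sequence, with one linear and one quadratic relation per wide edge. Its Hochschild cohomology is the Koszul homology of these relations together with the $x_i-y_i$. The linear relations identify every edge in position $i$ with $x_i$. One linear relation is left over, and all quadratic relations become zero. Thus $\HH^*(B)$ is $q^{n-1}R$ tensored with an exterior algebra having one generator of degree $a^2t^{-1}$ and $n-1$ generators of degree $q^{-2}a^2t^{-1}$.

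This gives (i). It gives (iv) as well, both sides being $[N][N-1]^{n-1}$. The product of the units is an indivisible element of $\HH^0(B)$ of degree $q^{n-1}$, so it generates $\HH^0(B)$ over $R$. This is (ii). Statement (iii) follows by removing the wide edges one at a time with (F2).

Next we show that the last map kills the image of $d_P$. Let $\xi\in\HH^1(B)$ and $\phi\in\Hom(B,R)$. On $\HH^*(R)$ we have $d_P=\sum P(x_i)\,\partial/\partial\theta_i$. So $\phi(d_P\xi)=d_P(\phi\xi)$ lies in the ideal generated by the $P(x_i)$, and it vanishes as a foam. By (iii) and adjunction, such $\phi$ span the foams from $W$ to the identity web. The gluing pairing is perfect, so $d_P\xi$ maps to zero.

It remains to prove exactness. Specialize to a field, with $P=x^N$. Then $(\HH^*(B),d_P)$ is a complex of length $n$ of finite free modules over a polynomial ring in $n$ variables. By (\ref{clifford}) its homology has finite length. The acyclicity lemma [PS] shows that it is exact except at $\HH^0$.

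This holds over every field. By the graded Nakayama lemma, the universal complex is therefore a resolution of a free graded $A$-module. That module surjects onto $\cF_P(\widehat W)$ and has the same graded rank by (iv), so the two coincide. $\square$

\medskip

Applying the lemma to each term of $T_\beta$ gives an $R$-linear quasi-isomorphism
\begin{equation}\label{model}
\big((qa^{-1})^n\HH^*(T_\beta)\otimes A,\ \partial+d_P\big)\lra C_P(\hat\beta).
\end{equation}

\step{3. Maps with supports.}

From now on derived categories, local cohomology and completions are graded. We use the standard properties of local cohomology and derived completion [St]. In particular, completion is left adjoint to the inclusion of complete complexes, and it commutes with restriction of scalars. The homogeneous elements for which a given complex is complete are those of a radical ideal. This ideal contains every element that acts nilpotently, and completing at another ideal does not shrink it.

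Let $E,E'$ be finite sets, and let $M,M'$ be bounded complexes of bigraded modules over $\Z[E]$ and $\Z[E']$. Put $O=\Z[E\sqcup E']$. The homogeneous $\Z$-linear maps from $M$ to $M'$ span a complex $\cH$ of $O$-modules. For an equivalence relation $\rho$ on $E\sqcup E'$, let $I_\rho\subset O$ be generated by the $x_e-x_{e'}$ with $e\sim e'$. Define
$$\Hom_\rho(M,M')=H^0(\mathrm R\Gamma_{I_\rho}\cH)=\mathop{\mathrm{colim}}_r\ \Hom_{D(O)}(O/I_\rho^r,\cH),$$
allowing all bidegrees. This imitates Grothendieck's definition of differential operators.

A \emph{kernel} for $\rho$ is a triple $(K,\kappa,\phi)$ consisting of
\begin{itemize}
\item an object $K$ of $D(O)$ whose homology is bounded and killed by a power of $I_\rho$,
\item an element $\kappa\in H^0(K)$ of bidegree zero,
\item a homogeneous morphism $\phi:K\to\cH$ in $D(O)$.
\end{itemize}
Since $\mathrm R\Gamma_{I_\rho}K=K$, the map $\phi$ lifts uniquely to $\mathrm R\Gamma_{I_\rho}\cH$. The image of $\kappa$ is a class in $\Hom_\rho$, and every homogeneous class comes from a kernel $(O/I_\rho^r,1,\phi)$.

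In any kernel, $\kappa$ extends to a map $O/I_\rho^r\to K$ for large $r$. So two kernels give the same class exactly when they receive maps, compatible with $\kappa$ and $\phi$, from a common kernel. Any construction that is unchanged by such maps is therefore well defined on classes. We need three operations.

\emph{Composition.} Take kernels for $(M,M',\rho)$ and $(M',M'',\rho')$. Form $K'\otimes^L_{\Z[E']}K$, with the element $\kappa'\otimes\kappa$ and with the map $\phi'\otimes\phi$ followed by composition. The generators of $I_\rho$ and $I_{\rho'}$ act nilpotently on it. Hence it is a kernel for the relation that $\rho$ and $\rho'$ together generate on $E\sqcup E''$. This composition is associative and biadditive.

\emph{Forgetting.} If $\rho_0\subset\rho$, a kernel for $\rho$ is also a kernel for $\rho_0$. The resulting map $\Hom_\rho\to\Hom_{\rho_0}$ respects composition. It is bijective if $I_\rho$ is generated by $I_{\rho_0}$ and by elements that act null-homotopically on $\cH$, because local cohomology along such elements changes nothing.

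\emph{Linear maps.} A chain map $f$ killed by $I_\rho$ has a class $[f]$, with kernel $(O/I_\rho,1,f)$. A homotopy killed by $I_\rho$ does not change this class. We have $[f'][f]=[f'f]$, since both kernels map to the underived tensor product of the kernels of $f'$ and $f$.

Call $\rho$ \emph{outgoing} if every element of $E$ is equivalent to an element of $E'$. Write $\Lambda_E$ for completion at $(x_e:e\in E)$.

\begin{lemma}\label{l-complete}
If $\rho$ is outgoing, a class $\psi\in\Hom_\rho(M,M')$ induces a map $\Lambda\psi:\Lambda_EM\to\Lambda_{E'}M'$ in $D(\Z)$. The construction is additive, respects composition, and commutes with forgetting to a smaller outgoing relation. If $E=E'$ and $f$ is $\Z[E]$-linear, then $\Lambda[f]$ is the completion of $f$.
\end{lemma}

\emph{Proof:} Choose a kernel and put $Y=K\otimes^L_{\Z[E]}M\in D(O)$. The element $\kappa$ gives a map $M\to Y$ in $D(\Z[E])$. Evaluation of $\phi$ gives a map $Y\to M'$ in $D(\Z[E'])$.

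The complex $\Lambda_{E'}Y$ is complete for the $x_{e'}$, $e'\in E'$. It is also complete for $I_\rho$, whose generators act nilpotently. As $\rho$ is outgoing, it is complete for all $x_e$, $e\in E$. Therefore $M\to\Lambda_{E'}Y$ extends uniquely over $\Lambda_EM$ in $D(\Z[E])$. Define $\Lambda\psi$ as
$$\Lambda_EM\lra\Lambda_{E'}Y\lra\Lambda_{E'}M'.$$
By uniqueness, this is unchanged by maps of kernels. It is additive in $\phi$ and does not refer to $\rho$. The last assertion is the case $K=\Z[E]$.

For a composite $\psi'\psi$ put $Y''=K'\otimes^L_{\Z[E']}Y$. The map $Y\to\Lambda_{E''}Y''$ is linear over $\Z[E\sqcup E']$, and its target is complete for $E'$. So it extends over $\Lambda_{E'}Y$. By uniqueness, $\Lambda_EM\to\Lambda_{E'}Y\to\Lambda_{E''}Y''$ is the extension that defines $\Lambda(\psi'\psi)$. Uniqueness also shows that the extension over $\Lambda_{E'}Y$ is natural for the map $Y\to M'$. Hence $\Lambda(\psi'\psi)=\Lambda\psi'\,\Lambda\psi$. $\square$

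\begin{lemma}\label{l-vanish}
Let $\psi\in\Hom_\rho(M,M')$ and $\psi'\in\Hom_{\rho'}(M',M'')$ have a composite with outgoing relation. Suppose that $x_e$ acts invertibly on $M'$ for some $e\in E'$, and that $\rho$ and $\rho'$ together connect $e$ to some $e''\in E''$. Then $\Lambda(\psi'\psi)=0$.
\end{lemma}

\emph{Proof:} Since $x_e$ is invertible on $\cH$, we may replace the kernel $K$ of $\psi$ by $K[x_e^{-1}]$. On $K'\otimes^LK$ the element $x_e$ is then invertible and $x_e-x_{e''}$ is nilpotent. So $x_{e''}$ is invertible, and $\Lambda_{E''}Y''=0$. $\square$

\step{4. Movies, and the proof of Proposition~\ref{p-functor}.}

For later use we treat three families of theories at once. Abbreviate $N=N_\nu$, $N'=N_{\nu+1}$ and $d=N'-N$.
\begin{center}
\begin{tabular}{c|c|c|c}
family & $A$ & $P$ & $q$-degree used for $q^ia^j$\\ \hline
I & $S_\nu$ & $x^N+p$ & $i+jN$\\
II & $S_{\nu+1}[z]$ & $x^{N'}+zx^N+p$ & $i+jN'$\\
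III & $S_\nu$ & $x^{N'}+x^N+p$ & $i+jN \bmod d$
\end{tabular}
\end{center}
In family II the variable $z$ has $q$-degree $2d$. Family III is graded only modulo $d$. Each family has complexes $M(D)$ defined as in (\ref{defM}), and family I is the one from Section 1. The maps and homotopies of (F4) act on these complexes term by term in $\nu$.

For a movie $m$ from $D$ to $D'$, let $\rho(m)$ relate the edges that lie on the same component of the surface. Suppose that $m$ is constant outside a union $\Delta$ of disjoint discs. Let $\rho_\Delta$ be generated by the pairs of an edge of $D$ and an edge of $D'$ that share a point outside $\Delta$. The chain map $f_m$ of the movie is killed by $I_{\rho_\Delta}$. So is any homotopy that comes from the web complexes inside $\Delta$.

Call $m$ \emph{simple} if, in addition, the part of the surface over $\Delta$ is a union of discs. The boundary of each such disc is connected. It consists of arcs of $D$, arcs of $D'$, and vertical segments over $\partial\Delta$. Hence $\rho(m)$ is generated by $\rho_\Delta$ and by pairs of edges on one link component of $D$ or of $D'$. For those pairs, $x_e-x_{e'}$ is null-homotopic on $\cH$. Thus for a simple movie the forgetful map
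\begin{equation}\label{bij}
\Hom_{\rho(m)}(M(D),M(D'))\lra\Hom_{\rho_\Delta}(M(D),M(D'))
\end{equation}
is bijective.

A single Reidemeister or Morse move $\mu$ is a simple movie. Let $\Phi(\mu)\in\Hom_{\rho(\mu)}$ be the class that forgets to $[f_\mu]$. A planar isotopy gives an isomorphism that matches the edge variables, and hence also a class. For any movie $m$, define $\Phi(m)\in\Hom_{\rho(m)}$ as the composite of the classes of its steps.

If $m$ is constant outside $\Delta$, each of its steps forgets to the class of its chain map for $\rho_\Delta$. So $\Phi(m)$ forgets to $[f_m]$. If $m$ is simple, this determines $\Phi(m)$ by (\ref{bij}).

Two movies of isotopic surfaces are related by planar isotopies, exchanges of distant moves, and the movie moves of [CS]. The first kind of change is harmless by naturality. In the other two, both sides are simple movies. Their chain maps are equal for an exchange, and are homotopic inside the disc for a movie move, by (F4). So the two sides have the same class.

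It follows that $\Phi$ is a functor on \emph{all} link cobordisms. For a morphism of $\Cob$ the relation $\rho(m)$ is outgoing, and we let $\bH(m)$ be the map induced by $\Lambda\Phi(m)$. Lemma~\ref{l-complete} completes the proof of Proposition~\ref{p-functor}. $\square$

\medskip

The same reasoning applies to dots. Insert multiplication by a polynomial in edge variables at some frame of a movie. Its class does not change when a variable slides through a crossing, since the sliding homotopy is $\Z[E]$-linear. It commutes with a move when its variables sit outside the disc of that move. So \emph{each variable may be moved anywhere on its component of the surface}.

In the same way, the actions of $S$ and $\kk^\infty$ commute with every $\Phi(m)$.

\step{5. Closed braids, and the proof of Proposition~\ref{p-braid}.}

We again treat all three families. Let $D=\hat\beta$, and let $x_1,\dots,x_n$ be the variables of the closing edges. Put $J_r=(\sigma_1^r,\dots,\sigma_n^r)$.

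Every $x_e$ is homotopic to some $x_i$, and $J_1R$ has radical $(x_1,\dots,x_n)$. Therefore $\Lambda M(D)$ is the completion of $M(D)$ at $J_1$. In other words, it is the homotopy limit over $r$ of the Koszul complexes of $M(D)$ for $\sigma_1^r,\dots,\sigma_n^r$.

Koszul complexes commute with $\prod'$. Use (\ref{model}) and the freeness in Lemma~\ref{l-resolve}. The $r$-th Koszul complex then becomes the reduced product over $\nu$ of
$$(V_r\otimes A,\ \partial+d_P),\qquad V_r=(qa^{-1})^n\,\HH^*(T_\beta)/J_r\otimes\kk,$$
compatibly in $r$. Fix $r$ and $(i,j)$, and let $\nu$ be large.

The polynomials $h_{N+1-k}$ and $h_{N'+1-k}$ then lie in $J_r$. So $d_P=d_p$ on $V_r\otimes A$.

The module $V_r$ has finite rank. We claim that the part of $V_r\otimes A$ in the $q$-degree used for $q^ia^j$ is $(V_r\otimes S)_{i,j}$.
\begin{itemize}
\item In family I each $c_l$ has $q$-degree at least $N$. So a homogeneous element of $q$-degree $i+jN$ has a bounded number of factors $c_l$, and hence a bounded bidegree $(i',j')$. The equation $i'+j'N=i+jN$ then forces $(i',j')=(i,j)$.
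\item In family II the number of factors $c_l$ and $z$ is bounded in the same way. If there are $s$ factors $z$, then $i'+j'N'+2s(N'-N)=i+jN'$. Since $1\ll N\ll N'$, this forces $s=0$ and $(i',j')=(i,j)$.
\item In family III all degrees in $V_r\otimes S_\nu$ are $O(\nu N)$, which is much smaller than $d$. The congruence is thus an equality, and we are back in family I.
\end{itemize}

Hence the $r$-th Koszul complex is quasi-isomorphic to $(C_p(\beta)/J_r)^\infty$ in each bidegree. For fixed $j$, the $q$-degrees in $C_p(\beta)$ are bounded below. So in each bidegree the tower is eventually constant, with value $C_p(\beta)^\infty$. Taking homology proves Proposition~\ref{p-braid}. $\square$

\medskip

Each tridegree of $H_p(\beta)$ is a finitely presented $\kk$-module, and $\bH(m)$ is $\kk^\infty$-linear. Therefore $\bH(m)$ is represented in each tridegree by a sequence of homomorphisms, unique up to finitely many terms. Denote the sequences for the three families by $f^{\rm I}_\nu=f_\nu$, $f^{\rm II}_\nu$ and $f^{\rm III}_\nu$.

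\step{6. Changing $N$, and the proof of Proposition~\ref{p-stable}.}

Setting $z=0$ maps family II at index $\nu$ to family I at index $\nu+1$. Setting $z=1$ and reducing to $S_\nu$ maps family II to family III.

These base changes are $\Z[E]$-linear and commute with the chain maps of all moves. So they commute with $\Phi$. Under the identifications just made, they induce the identity on $H_p(\beta)$. Thus
\begin{equation}\label{basechange}
f^{\rm I}_{\nu+1}=f^{\rm II}_\nu=f^{\rm III}_\nu\qquad\text{for large }\nu.
\end{equation}

It remains to compare families III and I. Write $Q=x^N+p$ and $P=x^{N'}+Q$. Since $p^\nu=0$ in $S_\nu[x]$, the polynomial $Q$ divides $x^{\nu N}$. As $N'>2\nu N$, we get
$$P=Qu,\qquad u=1+x^{N'}/Q,\qquad u\equiv1\bmod Q,\qquad u(0)=1 .$$
In particular $u$ is monic of degree $d$, and it is idempotent modulo $P$.

For a foam $F$, let $F^u$ be obtained by decorating each facet with the product of $u$ over the variables of that facet. Let $u_\Gamma$ be the idempotent $(\Gamma\times[0,1])^u$.

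\begin{lemma}\label{l-compare}
The rule $F\mapsto F^u$ defines an isomorphism $\cF_Q(\Gamma)\cong u_\Gamma\cF_P(\Gamma)$. It is compatible with all gluings and with the grading modulo $d$.
\end{lemma}

\emph{Proof:} We first show that for closed foams
\begin{equation}\label{eval}
\langle F^u\rangle_P=\langle F\rangle_Q .
\end{equation}
Enlarge $S_\nu$ by inverting $2$ and splitting $Q$ and $u$ into linear factors; this extension is injective. Add an independent formal variable to each root and pass to power series. Call the deformed polynomials $\tilde Q$ and $\tilde u$, and let $X_1,\dots,X_N$ be the roots of $\tilde Q$.

Differences of roots are now nonzero divisors, so (F1) applies. Since $u\equiv1\bmod Q$, the polynomial $\tilde u$ is invertible modulo $\tilde Q$ and has a square root given by the binomial series. Hence there are polynomials $w$ and $v$, of degrees less than $N'$ and $N$, with
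$$w\equiv1\bmod\tilde Q,\qquad w\equiv0\bmod\tilde u,\qquad v^2\tilde u\equiv1\bmod\tilde Q,$$
which become $u$ and $1$ when the formal variables are set to zero.

Only colorings by $X_1,\dots,X_N$ contribute to $\langle F^w\rangle_{\tilde Q\tilde u}$. For these we have $F_{ij}=F_i$ whenever $i\leq N<j$. Therefore
$$\langle F^w\rangle_{\tilde Q\tilde u}=\sum_c\langle F,c\rangle_{\tilde Q}\prod_{i\leq N}v(X_i)^{\chi(F_i)}.$$
Decompose $F$ into open facets, seams and singular points. Such a stratum lies in $F_i$ exactly when the thickest adjacent facet carries pigment $i$. So $\chi(F_i)$ is the sum, over the facets carrying $i$, of integers that depend only on the facet.

The right side is thus the $\tilde Q$-evaluation of $F$ with extra decorations, made of powers of $v$ and of its inverse modulo $\tilde Q$. Setting the formal variables to zero removes these decorations and gives (\ref{eval}).

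Apply (\ref{eval}) to $\Gamma\times S^1$. It says that the trace of $u_\Gamma$ is the rank of $\cF_Q(\Gamma)$. So $u_\Gamma\cF_P(\Gamma)$ is projective of that rank.

Now take a basis $F_b$ of $\cF_Q(\Gamma)$ and a dual basis $G_b$, both represented by combinations of foams. By (\ref{eval}), the $F_b^u$ and $G_b^u$ are again dual. The $F_b^u$ therefore span a direct summand of full rank, so they form a basis of $u_\Gamma\cF_P(\Gamma)$. Every foam $F$ then satisfies $F^u=\sum_b\langle G_bF\rangle_QF_b^u$, which proves the isomorphism. Gluing is respected because the decorations are idempotent. The grading is respected by (F1). $\square$

\medskip

For a tangle diagram $T$, the operators $u(x_e)$ are commuting idempotent chain maps. They split $C_P(T)$ into summands. By Lemma~\ref{l-compare} and dot migration, the summand on which all of them equal $1$ is $C_Q(T)$. Write $\iota$ and $\pi$ for its inclusion and projection. On each of the other summands some $u(x_e)$ vanishes. There $x_e$ is invertible, because $u(0)=1$.

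For a link diagram, $\iota$ and $\pi$ induce $\Z[E]$-linear maps between the complexes $M(D)$ of families I and III. This is because the degrees in $C_Q(D)$ are $O(\nu N)$, so nothing is lost by reducing them modulo $d$.

Let $\mu$ be an elementary move, with local chain maps $f_\mu^P$ and $f^Q_\mu$. We claim that
\begin{equation}\label{local}
\pi f^P_\mu\iota\simeq\varepsilon_\nu(\mu)f^Q_\mu
\end{equation}
inside the disc, for a sign $\varepsilon_\nu(\mu)$. For Morse moves this is immediate from Lemma~\ref{l-compare}.

For a Reidemeister move, the idempotents at the boundary points commute with all maps and homotopies. So $f_\mu^P$ restricts to a homotopy equivalence between the summands where these idempotents equal $1$. Every edge lies on a strand that reaches the boundary, so its idempotent is homotopic to a boundary idempotent. Hence these summands differ from the images of $\iota$ only by contractible complexes. Thus $\pi f_\mu^P\iota$ is a homotopy equivalence.

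It follows that $\pi f_\mu^P\iota$ differs from $f^Q_\mu$ by a unit of the ring (\ref{rigid}) for $Q$, homogeneous of degree zero modulo $d$. The degrees of that ring lie between $0$ and $(2\nu+6)N<d$, and its degree zero part is $\Z$. So the unit is $\pm1$, which proves (\ref{local}).

Now let $m$ represent a morphism of $\Cob$, and consider $\pi\,\Phi^{\rm III}(m)\,\iota$. At each intermediate frame, write the identity as $\iota\pi$ plus the projections to the other summands, and expand.

Every edge of every frame lies on a component of the surface that reaches the last frame. By Lemma~\ref{l-vanish}, a term that passes through one of the other summands acts as zero on completions. The remaining term is computed by (\ref{local}) and (\ref{bij}). We obtain
\begin{equation}\label{global}
\Lambda\pi\circ\Lambda\Phi^{\rm III}(m)\circ\Lambda\iota=(\varepsilon_\nu(m))_\nu\cdot\Lambda\Phi^{\rm I}(m).
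\end{equation}

\begin{lemma}\label{l-identity}
For a closed braid, $\Lambda\pi$ and $\Lambda\iota$ induce the identity of $H_p(\beta)^\infty$.
\end{lemma}

\emph{Proof:} We lift $\pi$ to the resolutions (\ref{model}). We have
$$d_P=d_Q+\sum_kb_kD_k,\qquad b_k=(-1)^{k-1}h_{N'+1-k}.$$
For large $\nu$, each monomial of $b_k$ is divisible by some $x_i^{\nu N}$, and hence by $Q(x_i)$. So $b_k=\sum_ir_{ki}Q(x_i)$, with homogeneous $r_{ki}\in R\otimes S_\nu$ whose monomials have degree at least $N'-n-\nu N$ in the $x_i$.

Put $\eta_k=\sum_ir_{ki}\theta_i$. By (\ref{clifford}), $d_Q\eta_k+\eta_kd_Q=b_k$. Define
$$g=\sum_{s\geq0}\ \sum_{k_1<\dots<k_s}\eta_{k_1}\cdots\eta_{k_s}D_{k_s}\cdots D_{k_1}.$$
Move $d_Q$ through $g$ from the left. It anticommutes with the $D_k$, and passing $\eta_k$ produces $b_k$. Using $D_k^2=0$, we get
$$d_Qg-gd_Q=g\sum_kb_kD_k,\qquad\text{that is,}\qquad d_Qg=gd_P .$$
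The map $g$ is $R$-linear, commutes with $\partial$, and is the identity on $\HH^0$.

Let $F$ be a foam coming from $\HH^0$. The symmetric polynomial $\prod_iu(x_i)$ migrates to every horizontal section of $F$, so $u_\Gamma F=F^u$. Hence $\pi$ sends the class of $F$ for $P$ to the class of $F$ for $Q$. This shows that $g$ lifts $\pi$.

For fixed $r$ and large $\nu$, the $r_{ki}$ vanish modulo $J_r$, and $g$ is the identity there. So $\Lambda\pi$ induces the identity. The same then holds for $\Lambda\iota$, because $\pi\iota=1$. $\square$

\medskip

By (\ref{global}) and Lemma~\ref{l-identity}, $f^{\rm III}_\nu=\varepsilon_\nu(m)f^{\rm I}_\nu$ for large $\nu$. Together with (\ref{basechange}), this proves Proposition~\ref{p-stable}. $\square$

\step{7. Proof of Theorem~\ref{t-main}.}

Let $\nu_0$ be the first index. The products $\varepsilon_{\nu_0}\cdots\varepsilon_{\nu-1}$ are sign-valued functions on a finite set of types of moves. Choose an infinite set $\Omega$ of indices $\nu$ for which this function is the same.

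Let $m$ be a movie between closed braids that represents a morphism of $\Cob$. By Proposition~\ref{p-stable}, in each tridegree $f_\nu$ is constant for large $\nu\in\Omega$. Define $H_p(m)$ to be this constant value.

By Proposition~\ref{p-functor}, $H_p(m)$ depends only on the isotopy class of the surface, and it respects composition and identities. We thus have a functor on the full subcategory of closed braids. Every link is isotopic to a closed braid, so this subcategory is equivalent to $\Cob$, and the functor extends.

Property (a) follows from the degree $(1-N)\chi(\Sigma)$ in (F4). Property (b) follows from the remark on dots at the end of Subsection 4.

For (c), note that the homotopy equivalence of Rouquier complexes is defined over $\Z$. By (F3) it gives a homotopy equivalence $f$ of foam complexes, of degree zero. By (\ref{rigid}), $f$ is homotopic inside the disc to the map of (F4), up to sign.

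The proof of Lemma~\ref{l-complete} applies directly to the kernel $(O/I_{\rho_\Delta},1,f)$. Indeed, each $x_e$ is homotopic on $M(D)$ to the variable of a closing edge, and closing edges lie outside the disc. The two actions of $R$ on this kernel agree, so the resulting map is the completion of $f$ at $J_1$. The naturality in Lemma~\ref{l-resolve} identifies it with the map induced on $H_p$ by the equivalence of Rouquier complexes. $\square$

\step{8. Ribbon concordances and caps.}

\emph{Proof of Theorem~\ref{t-ribbon}:} Present $\Sigma$ by births, an isotopy, saddles in disjoint discs, and a second isotopy. Form a graph whose vertices are the components of $L$ and the new circles, with one edge for each saddle. It is a forest, and each tree contains exactly one component of $L$.

Let $\overline\Sigma$ be the reversed concordance, which also lies in $\Cob$. In $\overline\Sigma\circ\Sigma$ the second isotopy cancels against its reverse. Each saddle is then followed by its own reverse, forming a tube. By (F2), the chain map of this pair is multiplication by $\pm Q_\nu[x_e,x_{e'}]$.

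Forget the equivalences between edges that the tubes create. The remaining relation is that of the cylinder on $L$ together with some spheres, so it is still outgoing. Move the dots back to the frame just after the births, and cancel the first isotopy against its reverse.

What remains consists of the births, a product of divided differences indexed by the edges of the forest, and the deaths. Take a new circle that is a leaf of the forest. Its death extracts the coefficient of $x^{N_\nu-1}$ in $Q_\nu[x,x']$, which is $1$. Removing leaves one at a time, we find that the composite is $\pm1$ for every $\nu$. Hence $H_p(\overline\Sigma)H_p(\Sigma)=\pm1$. The gradings are preserved because $\chi(\Sigma)=0$. $\square$

\medskip

\emph{Proof of Proposition~\ref{p-sharp}:} The splitting saddle $U\to U\sqcup U$, followed by the given cobordism, is isotopic to the identity of $U$. So the map of the saddle must be injective.

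The nonzero class $1\in H_p(U)$ has degree $qa^{-1}$. By (a), its image has degree $q^0a^0t^0$. However, $H_p(U\sqcup U)$ is a subgroup of $q^2a^{-2}\kk[x_1,x_2]\otimes\bigwedge[\theta_1,\theta_2]$, in which everything of degree $a^0$ has degree $t^{-1}$. The image of $1$ is therefore zero, a contradiction. $\square$

\bigskip
\noindent{\bf References}
\medskip

\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

[A] M.~Abel, HOMFLY-PT homology for general link diagrams and braidlike isotopy, arXiv:1607.00314.

[BC] W.~Ballinger and L.~Conners, HOMFLY homology for oriented tangles, arXiv:2611.09367.

[BN] D.~Bar-Natan, Khovanov's homology for tangles and cobordisms, \emph{Geom. Topol.} 9 (2005), 1443--1499.

[BM] M.~Borodzik and M.~Malashchuk, Non-determinacy of HOMFLY-PT homology for diagrams, arXiv:2607.20256.

[CGL+] C.~Caprau, N.~Gonz\'alez, C.~R.~S.~Lee, A.~Lowrance, R.~Sazdanovi\'c and M.~Zhang, On Khovanov homology and related invariants, arXiv:2002.05247.

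[CS] J.~S.~Carter and M.~Saito, Reidemeister moves for surface isotopies and their interpretation as moves to movies, \emph{J. Knot Theory Ramifications} 2 (1993), 251--284.

[D] P.~Deligne, La cat\'egorie des repr\'esentations du groupe sym\'etrique $S_t$, lorsque $t$ n'est pas un entier naturel, in \emph{Algebraic groups and homogeneous spaces}, Tata Inst. Fund. Res., 2007.

[DGR] N.~Dunfield, S.~Gukov and J.~Rasmussen, The superpolynomial for knot homologies, \emph{Experiment. Math.} 15 (2006), 129--159.

[ETW] M.~Ehrig, D.~Tubbenhauer and P.~Wedrich, Functoriality of colored link homologies, \emph{Proc. London Math. Soc.} 117 (2018), arXiv:1703.06691.

[EKh] B.~Elias and M.~Khovanov, Diagrammatics for Soergel categories, arXiv:0902.4700.

[EKr] B.~Elias and D.~Krasner, Rouquier complexes are functorial over braid cobordisms, \emph{Homology Homotopy Appl.} 12 (2010).

[GP] M.~Geck and G.~Pfeiffer, \emph{Characters of finite Coxeter groups and Iwahori--Hecke algebras}, Oxford University Press, 2000.

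[H] J.~Higgins, Minimal $\mathfrak{sl}_N$ complexes of rational tangles via the Fukaya category, arXiv:2610.20558.

[Ka] S.~Kang, Link homology theories and ribbon concordances, arXiv:1909.06969.

[K1] M.~Khovanov, Triply-graded link homology and Hochschild homology of Soergel bimodules, arXiv:math/0510265.

[K2] M.~Khovanov, Link homology and categorification, arXiv:math/0605339.

[KR1] M.~Khovanov and L.~Rozansky, Matrix factorizations and link homology, arXiv:math/0401268.

[KR2] M.~Khovanov and L.~Rozansky, Matrix factorizations and link homology II, arXiv:math/0505056.

[Kr] D.~Krasner, Integral HOMFLY-PT and $sl(n)$-link homology, \emph{Int. J. Math. Math. Sci.} (2010).

[LZ] A.~S.~Levine and I.~Zemke, Khovanov homology and ribbon concordances, arXiv:1903.01546.

[MV] M.~Mackaay and P.~Vaz, The diagrammatic Soergel category and $sl(N)$-foams, for $N\geq4$, arXiv:0911.2485.

[MWW] S.~Morrison, K.~Walker and P.~Wedrich, Invariants of 4-manifolds from Khovanov--Rozansky link homology, arXiv:1907.12194.

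[PS] C.~Peskine and L.~Szpiro, Dimension projective finie et cohomologie locale, \emph{Publ. Math. IH\'ES} 42 (1973), 47--119.

[QR] H.~Queffelec and D.~Rose, The $\mathfrak{sl}_n$ foam 2-category: a combinatorial formulation of Khovanov--Rozansky homology via categorical skew Howe duality, \emph{Adv. Math.} 302 (2016), 1251--1339.

[Ra] J.~Rasmussen, Some differentials on Khovanov--Rozansky homology, \emph{Geom. Topol.} 19 (2015), 3031--3104.

[RW] L.-H.~Robert and E.~Wagner, A closed formula for the evaluation of $\mathfrak{sl}_N$-foams, arXiv:1702.04140.

[RoW] D.~Rose and P.~Wedrich, Deformations of colored $\mathfrak{sl}_N$ link homologies via foams, \emph{Geom. Topol.} 20 (2016), 3431--3517.

[St] The Stacks Project, chapter \emph{More on Algebra}, sections on derived completion, and chapter \emph{Dualizing Complexes}, sections on local cohomology.

[W] H.~Wu, Braids, transversal links and the Khovanov--Rozansky theory, arXiv:math/0508064.

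[Z] I.~Zemke, Knot Floer homology obstructs ribbon concordance, \emph{Ann. of Math.} 190 (2019), 931--947.

\end{document}
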